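\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\D}{{\rm d}}
\newcommand{\dx}{\,\D x}
\newcommand{\dy}{\,\D y}
\newcommand{\dt}{\,\D t}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\sz}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iom}{\int_{\Omega}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\osig}{\overline{\sigma}}
\newcommand{\hsig}{\hat{\sigma}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}

\title{Differentiability of the stress in perfect plasticity with Tresca's and other isotropic yield conditions}
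\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent0em
\parskip1.2ex
\maketitle

\begin{abstract}
We consider the Hencky and the Prandtl--Reuss model of perfect plasticity. For the von Mises yield condition it is
classical that the stress tensor is of class $W^1_{2,\loc}$. We prove the same for Tresca's condition
\[
\lambda_{\max}(\sigma)-\lambda_{\min}(\sigma)\leq 2k
\]
and, in any dimension, for every isotropic convex yield condition which bounds the deviatoric stress. No smoothness or
curvature of the yield surface is required. The result also holds for all isotropic conditions in the plane and, in three
dimensions, for all Drucker--Prager cones, for no-tension materials and for the Mohr--Coulomb condition with friction angle
larger than $\arcsin(1/3)$. Isotropy cannot be dropped: for a polyhedral condition with cubic symmetry the stress may
jump although the data are smooth.\footnote{AMS-Classification: 49N60, 74C05, 74G40}
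\end{abstract}

\section{Introduction}\label{intro}

Perfect plasticity is a classical source of variational problems with mixed linear-superlinear growth. The displacement
is in general just a function of bounded deformation. It may jump, and it need not be unique. The stress tensor is unique, and
the basic regularity question is whether it has locally square integrable first derivatives. We refer to \cite{Te} and \cite{FS}
for the background and recall only the results which lead to our problem.

The material is described by a convex set $K$ of admissible stresses. For the von Mises set $\{|\xi^D|\leq k\}$, where $\xi^D$ is
the deviatoric part of $\xi$, the question was answered positively by Seregin \cite{Se1} and by Bensoussan and Frehse \cite{BeF1} in
the static (Hencky) case. The quasistatic (Prandtl--Reuss) case is treated in \cite{BeF2} and by Demyanov \cite{De}. These results are
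the starting point of the finer theory, for instance of the pointwise form of the flow rule \cite{FGM}.

The Drucker--Prager condition
\begin{equation}\label{dp}
K=\big\{\xi:\ |\xi^D|+a\tr\xi\leq k\big\}\,,\qquad a>0\,,\ k\geq 0\,,
\end{equation}
depends on the pressure. It was studied by Seregin \cite{Se2} in the static case, and Babadjian and Mora \cite{BM} proved the
differentiability of the stress for the quasistatic problem in two dimensions.

The most general result known to us is due to Babadjian, Giacomini and Mora \cite{BGM}. They admit any pressure independent
set $K$ whose deviatoric section is compact and has a $C^2$-boundary with positive definite second fundamental form.

All these sets have curved deviatoric sections. This excludes the oldest yield condition, Tresca's bound on the maximal shear stress,
\begin{equation}\label{tresca}
K=\big\{\xi:\ \lambda_{\max}(\xi)-\lambda_{\min}(\xi)\leq 2k\big\}\,,\qquad k>0\,,
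\end{equation}
whose boundary contains segments in deviatoric directions as well as edges if the dimension is at least three. As far as we know, the
question has remained open for \eqref{tresca} even in the static case, and for \eqref{dp} in the three-dimensional quasistatic case.
We settle both.

The difficulty is visible in the Hencky energy density $F(\eps)=\sup_{\xi\in K}\{\xi:\eps-|\xi|^2/2\}$. In the von Mises case the second
derivatives of $F$ in deviatoric directions decay like $|\eps^D|^{-1}$, and this decay bounds the right-hand side of Caccioppoli's
inequality by the energy. For \eqref{tresca} in three dimensions let $\lambda_1\geq\lambda_2\geq\lambda_3$ be the eigenvalues of $\eps^D$.
In the unbounded region $\lambda_1-\lambda_3\geq 2k$, $|\lambda_2|\leq 2k/3$ we have
\[
F(\eps)=k(\lambda_1-\lambda_3)+\frac34\lambda_2^2+\frac16(\tr\eps)^2-k^2\,.
\]
Thus $F$ splits into a linear and a quadratic part, and there is no decay.

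Scalar densities $f_1(\partial_1w)+f_2(\partial_2w)$ with a linear and a superlinear part were studied by Bildhauer and Fuchs \cite{BF}.
They note that the usual $W^1_2$-bound for the stress is lost together with the decay. They obtain higher integrability nevertheless,
by using the diagonal form of the second derivative in Caccioppoli's inequality and estimating each entry according to its own
growth. A similar structure appears in the frame of principal stresses. In that frame the second derivative of an isotropic function splits into
one block for the diagonal entries and scalar blocks for the shear entries. The shear blocks always have the right size, and the
equilibrium equation allows us to remove the other block from the critical term.

We now fix the setting. Let $\Omega\subset\rz^n$, $n\geq2$, be a bounded Lipschitz domain and let $\Gamma\subset\partial\Omega$ be
nonempty and relatively open. By $\sz$ we denote the symmetric $n\times n$ matrices with the product $\xi:\zeta=\xi_{ij}\zeta_{ij}$.
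Repeated indices are summed, $\id$ is the unit matrix, $\xi^D=\xi-\frac1n(\tr\xi)\id$, and $\eps(w)$ is the symmetric gradient. The
compliance $A$: $\sz\to\sz$ is a constant, symmetric and positive definite linear map. It need not be isotropic. The set $K\subset\sz$
is always closed and convex, and it is called isotropic if
\begin{equation}\label{iso}
O\xi O^T\in K\qquad\mbox{for all }\xi\in K,\ O\in SO(n)\,.
\end{equation}
With $(\cdot,\cdot)$ denoting the scalar product of $L^2=L^2(\Omega;\sz)$ we let
\begin{align*}
V&:=\big\{w\in W^1_2(\Omega;\rz^n):\ w=0\mbox{ on }\Gamma\big\}\,,\\
\Sigma&:=\big\{\tau\in L^2:\ (\tau,\eps(w))=0\mbox{ for all }w\in V\big\}\,.
\end{align*}
The loads are represented by a stress field $\rho$ in equilibrium with them, so that $f:=-\dv\rho$ is the volume force. We impose the
usual safe load condition: there is $\alpha>0$ such that almost everywhere
\begin{equation}\label{safe}
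\rho+\xi\in K\qquad\mbox{for all }\xi\in\sz,\ |\xi|\leq\alpha\,.
\end{equation}
The class of admissible stress fields is $\mathcal{K}:=\{\tau\in\rho+\Sigma:\ \tau\in K\mbox{ a.e.}\}$.

In the Hencky model we are given a boundary displacement $u_0\in W^1_2(\Omega;\rz^n)$, and we suppose $\rho\in L^\infty(\Omega;\sz)$ and
$f\in W^2_{n,\loc}(\Omega;\rz^n)$. The stress $\osig$ solves the dual problem
\begin{equation}\label{H}
R[\tau]:=(\eps(u_0),\tau)-\frac12(A\tau,\tau)\to\max\qquad\mbox{in }\mathcal{K}\,.\tag{H}
\end{equation}

In the Prandtl--Reuss model the data, and hence $\mathcal K$, depend on $t\in[0,T]$. We suppose
\begin{gather*}
u_0\in W^1_2\big(0,T;W^1_2(\Omega;\rz^n)\big)\,,\qquad \rho,\ \dot\rho\in L^\infty\big((0,T)\times\Omega;\sz\big)\,,\\
f\in L^2\big(0,T;W^2_{n,\loc}(\Omega;\rz^n)\big)\,,\qquad \sigma_0\in\mathcal{K}(0)\cap W^1_{2,\loc}(\Omega;\sz)\,.
\end{gather*}
The stress $\osig\in W^1_2(0,T;L^2)$ is determined by $\osig(0)=\sigma_0$, $\osig(t)\in\mathcal{K}(t)$ and
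\begin{equation}\label{PR}
\int_0^T\big(A\dot{\osig}-\eps(\dot u_0),\tau-\osig\big)\dt\geq0\tag{PR}
\end{equation}
for all $\tau\in L^2(0,T;L^2)$ with $\tau(t)\in\mathcal{K}(t)$ a.e. For these formulations and their relation to the displacement
problem see \cite{Jo}, \cite{Su}, \cite{Te} and \cite{DDM}. The property under discussion is that for every $\Omega'\Subset\Omega$
\begin{equation}\label{reg}
\osig\in W^1_2(\Omega';\sz)\ \mbox{ in case \eqref{H}}\,,\qquad
\sup_{0\leq t\leq T}\|\osig(t)\|_{W^1_2(\Omega')}<\infty\ \mbox{ in case \eqref{PR}}\,.
\end{equation}

Section \ref{approx} provides an approximation which treats both models at once. In Section \ref{diff} we prove \eqref{reg} for all
isotropic sets $K$ with bounded deviatoric parts, in particular for \eqref{tresca} (Theorem \ref{theo 1}). We then turn to unbounded
deviatoric parts, in particular to \eqref{dp} with $n=3$ (Theorem \ref{theo 2}). In Section \ref{aniso} we show that without isotropy
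the stress has any order of differentiability below $1/2$ if the deviatoric parts are bounded, and in general no more.

\section{Approximation procedure}\label{approx}

We use the standard viscoplastic approximation (compare \cite{Jo}, \cite{Su}) and include the proofs for completeness. Isotropy is not
needed in this section.

Throughout the paper we fix a ball $B\Subset\Omega$ and functions $\eta$, $\chi\in C^\infty_0(B)$ with values in $[0,1]$ such that $\chi=1$ in a
neighborhood of $\spt\eta$. We let
\[
\varphi:=\eta^{16}\,,\qquad \Delta_hw:=w(\cdot+h)-w\,,\quad h\in\rz^n\,.
\]
Functions with compact support are extended by zero, and $\|\cdot\|_s$ is the $L^s$-norm. Constants $c$ may depend on the data, on $B$,
$\eta$, $\chi$ and on fixed exponents, but not on $\delta$, $t$ or $h$.

For $0<\delta<1$ let $g_\delta(\xi):=\dist(\xi,K)^2/(2\delta)$. This function is convex, and $Dg_\delta(\xi)=(\xi-\hat\xi)/\delta$, where
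$\hat\xi$ is the nearest point of $K$. The map $Dg_\delta$ is Lipschitz, and
\begin{equation}\label{normal}
Dg_\delta(\xi):(\zeta-\hat\xi)\leq0\qquad\mbox{for all }\zeta\in K\,.
\end{equation}
We look for $\sigma_\delta\in\rho+\Sigma$ and $v_\delta\in v_0+V$ such that
\begin{equation}\label{law}
\eps(v_\delta)=e_\delta+p_\delta\,,\qquad p_\delta:=Dg_\delta(\sigma_\delta)\,.
\end{equation}
In case \eqref{H} we set $v_0:=u_0$, $e_\delta:=A\sigma_\delta$. In case \eqref{PR} we set $v_0:=\dot u_0$, $e_\delta:=A\dot\sigma_\delta$ and require
$\sigma_\delta(0)=\sigma_0$. Note that $\dv\sigma_\delta=-f$. By \eqref{safe} and \eqref{normal} we have
\begin{equation}\label{diss}
d_\delta:=p_\delta:(\sigma_\delta-\rho)\geq\delta|p_\delta|^2+\alpha|p_\delta|\,.
\end{equation}
The quantities controlled by the energy are collected in
\[
\Theta_\delta:=1+\|v_0\|_{W^1_2(\Omega)}+\|f\|_{W^2_n(B)}+\|e_\delta\|_2+\|d_\delta\|_1\,.
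\]

\begin{lemma}\label{lemma approx}
Problem \eqref{law} has a solution, and
\begin{equation}\label{bound 1}
\|\sigma_\delta\|_2+\delta\|p_\delta\|_2^2\leq c\,.
\end{equation}
We have $\Theta_\delta\leq c$ in case \eqref{H} and $\int_0^T\Theta_\delta^2\dt\leq c$ in case \eqref{PR}. Each of the problems \eqref{H} and
\eqref{PR} has a unique solution $\osig$. As $\delta\to0$, $\sigma_\delta$ converges weakly to $\osig$ in $L^2$ and in $W^1_2(0,T;L^2)$, respectively.
\end{lemma}

\emph{Proof.} By Korn's inequality $\eps(V)$ is closed, hence $\Sigma^\perp=\eps(V)$. We write $s:=\sigma_\delta-\rho$.

In case \eqref{H} let $\sigma_\delta$ maximize $R[\tau]-\iom g_\delta(\tau)\dx$ in $\rho+\Sigma$. The Euler equation is \eqref{law}. Multiplying it by $s$ we get
\[
(As,s)+\|d_\delta\|_1=(\eps(u_0)-A\rho,s)\,,
\]
which gives the bounds. Since $\|\dist(\sigma_\delta,K)\|_2=\delta\|p_\delta\|_2\leq c\sqrt\delta$, weak cluster points belong to $\mathcal K$. Since
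$R[\sigma_\delta]\geq R[\tau]$ for $\tau\in\mathcal{K}$, they maximize the strictly concave functional $R$.

In case \eqref{PR} let $\ell:=\eps(v_0)-A\dot\rho$ and let $\Pi$ be the orthogonal projection onto $\Sigma$. Then \eqref{law} reads
\[
\Pi A\dot s=\Pi\big[\ell-Dg_\delta(\rho+s)\big]\,,\qquad s(0)=\sigma_0-\rho(0)\,.
\]
As $\Pi A$ is an isomorphism of $\Sigma$, this is an ordinary differential equation with Lipschitz right-hand side. It has a solution
$s\in W^1_2(0,T;\Sigma)$. Multiplication by $s$ and by $\dot s$ gives
\begin{gather}
(A\dot s,s)+\|d_\delta\|_1=(\ell,s)\,,\label{en 1}\\
(A\dot s,\dot s)+\frac{\D}{\D t}\,\frac\delta2\|p_\delta\|_2^2=(\ell,\dot s)+(p_\delta,\dot\rho)\,.\label{en 2}
\end{gather}
From \eqref{en 1} we obtain $\sup_t\|s\|_2+\int_0^T\|d_\delta\|_1\dt\leq c$. Since $|(p_\delta,\dot\rho)|\leq c\|d_\delta\|_1$ and $p_\delta(0)=0$, equation
\eqref{en 2} bounds $\int_0^T\|\dot s\|_2^2\dt$ and $\sup_t\delta\|p_\delta\|_2^2$. Returning to \eqref{en 1} we find
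$\|d_\delta\|_1\leq c(\|\ell\|_2+\|\dot s\|_2)$, and all the bounds follow.

A weak cluster point $\osig$ satisfies $\osig(0)=\sigma_0$ and $\osig(t)\in\mathcal{K}(t)$ as before. For $\tau$ as in \eqref{PR} we have
\[
\int_0^T\big(A\dot\sigma_\delta-\eps(v_0),\tau-\sigma_\delta\big)\dt=\int_0^T(p_\delta,\sigma_\delta-\tau)\dt\geq0\,.
\]
The quadratic term $2\int_0^T(A\dot\sigma_\delta,\sigma_\delta)\dt=(A\sigma_\delta(T),\sigma_\delta(T))-(A\sigma_0,\sigma_0)$ is weakly lower semicontinuous, so
$\osig$ solves \eqref{PR}. Given two solutions $\sigma^1$, $\sigma^2$, we test each inequality with the other solution on $(0,t)$ and with the
solution itself on $(t,T)$. The sum gives $(A(\sigma^1-\sigma^2),\sigma^1-\sigma^2)\leq0$ at time $t$, hence uniqueness. \qed

From now on we drop the index $\delta$. Thus $\sigma=\hsig+\delta p$ is the approximation, whereas $\osig$ is the true stress. In case \eqref{PR}
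estimates without a time integral are meant for almost every fixed $t$.

We recall the inequality $\|w\|_{L^{n/(n-1)}(B)}\leq c\|\eps(w)\|_1$ for $w\in V$ (see \cite{Te}, Chapter II). Together with Korn's inequality, Sobolev's embedding,
\eqref{diss} and \eqref{bound 1} it yields
\begin{equation}\label{bound 2}
\|p\|_1+\|\sigma:p\|_1+\|v\|_{L^{n/(n-1)}(B)}+\sqrt\delta\,\|v\|_{W^1_2(\Omega)}+\|f\|_{L^\infty(B)}\leq c\,\Theta\,.
\end{equation}
We also have
\begin{equation}\label{shift}
\|\Delta_h(\chi v)\|_s\leq c\,|h|^{1-n+n/s}\,\Theta\,,\qquad 1<s<\frac{n}{n-1}\,,\quad h\in\rz^n\,.
\end{equation}
Indeed, $w=\chi v$ satisfies $\partial_j\partial_jw=2\dv\eps(w)-\nabla\tr\eps(w)$. Hence the components of $w$ are linear combinations of
convolutions of the entries of $\eps(w)$ with the kernels $\kappa_i(z)=z_i/|z|^n$. By scaling $\|\Delta_h\kappa_i\|_s\leq c|h|^{1-n+n/s}$, and $\|\eps(w)\|_1\leq c\Theta$.

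Finally, let $\psi\in C^\infty_0(B)$ and $h+\spt\psi\subset B$. Testing $\dv\Delta_h\sigma=-\Delta_hf$ with $\psi\Delta_hv$ we get
\begin{equation}\label{diffeq}
\iom\psi\,\Delta_h\sigma:(\Delta_he+\Delta_hp)\dx=\iom\Big[\psi\,\Delta_hf\cdot\Delta_hv-\Delta_h\sigma:(\Delta_hv\otimes\nabla\psi)\Big]\dx\,.
\end{equation}
Here $\Delta_h\sigma:\Delta_hp\geq0$ by the convexity of $g$.

\begin{lemma}\label{lemma diff}
For fixed $\delta$ the fields $\sigma$ and $p$ are of class $W^1_{2,\loc}(\Omega;\sz)$, in case \eqref{PR} uniformly in $t$. Let $Q:=\partial_k\sigma:\partial_kp$ and
\[
S:=\iom\Big[\varphi\,\partial_kf_i\,\partial_kv_i-\partial_k\sigma_{ij}\,\partial_kv_i\,\partial_j\varphi-\varphi\,Q\Big]\dx\,,\qquad
Y:=\iom\varphi\,A\partial_k\sigma:\partial_k\sigma\dx\,.
\]
Then $Y=S$ in case \eqref{H}, and $Y(t)=Y(0)+2\int_0^tS\,\D t'$ for all $t$ in case \eqref{PR}.
\end{lemma}

\emph{Proof.} Take $\psi=\varphi$ and $|h|$ small in \eqref{diffeq}. The right-hand side is at most
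\[
c\,|h|\,\|\nabla v\|_2\Big(|h|\,\|\nabla f\|_{L^2(B)}+\|\eta^8\Delta_h\sigma\|_2\Big)\,.
\]
The term $(\varphi\Delta_h\sigma,\Delta_he)$ equals $(\varphi A\Delta_h\sigma,\Delta_h\sigma)$ in case \eqref{H}, and half the time derivative of this quantity in case
\eqref{PR}. Young's inequality and, in the second case, Gronwall's lemma give $\|\eta^8\Delta_h\sigma\|_2\leq c(\delta)|h|$. Since $B$ and $\eta$ are
arbitrary and $Dg$ is Lipschitz, the first claim follows. Now let $h$ be parallel to the $k$-th axis, divide \eqref{diffeq} by $|h|^2$, integrate
in time in case \eqref{PR}, let $h\to0$ and sum over $k$. \qed

\section{Higher differentiability}\label{diff}

\subsection{Yield conditions with bounded deviatoric stress}

In this subsection we suppose
\begin{equation}\label{bdd}
\sup_{\xi\in K}|\xi^D|<\infty\,.
\end{equation}
This covers \eqref{tresca}, with or without a tension cut-off, and all bounded sets $K$, for instance the capped cones of soil mechanics.

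\begin{theorem}\label{theo 1}
Let $n\geq2$ and let the general assumptions of Section \ref{intro} hold. If $K$ satisfies \eqref{iso} and \eqref{bdd}, then the solutions of
\eqref{H} and \eqref{PR} have the regularity \eqref{reg}. In particular this is true for Tresca's condition.
\end{theorem}

\emph{Proof of Theorem \ref{theo 1}.} There are four steps, and \eqref{bdd} enters only the third one. We let
\[
X:=\|\eta^8\nabla\sigma\|_2\,,\qquad [\xi,\zeta]:=\xi\zeta-\zeta\xi\,.
\]

\emph{Step 1. Splitting of the second derivative.}

\begin{proposition}\label{prop comm}
If $K$ is isotropic, then almost everywhere in $B$ we have for all $\lambda>0$
\begin{equation}\label{comm}
2\sum_{k=1}^n\big|[p,\partial_k\sigma]\big|\leq\lambda\,Q+\frac{n^2}{\lambda}\,\sigma^D:p\,.
\end{equation}
\end{proposition}

\emph{Proof of Proposition \ref{prop comm}.} First let $G\in C^2(\sz)$ be convex with $G(O\xi O^T)=G(\xi)$ for all $O\in SO(n)$. Then
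$DG(O\xi O^T)=O\,DG(\xi)\,O^T$. Fix $\xi$ and put $q=DG(\xi)$. We insert $O=\exp(tW)$ with $W$ skew-symmetric into both identities and
differentiate at $t=0$:
\begin{equation}\label{rot}
q:[W,\xi]=0\,,\qquad D^2G(\xi)\big([W,\xi],\zeta\big)=[W,q]:\zeta\quad\mbox{for all }\zeta\in\sz\,.
\end{equation}
The first relation says that the skew-symmetric matrix $[\xi,q]$ is orthogonal to all $W$. Hence $\xi$ and $q$ commute. In a common
orthonormal eigenbasis, with eigenvalues $\xi_i$ and $q_i$, the second relation gives
\[
D^2G(\xi)\big([W,\xi],[W,\xi]\big)=\sum_{i,j}(\xi_i-\xi_j)(q_i-q_j)W_{ij}^2\,.
\]
Since $W$ is arbitrary, convexity shows that each number $(\xi_i-\xi_j)(q_i-q_j)$ is nonnegative. Their sum over $i<j$ is
$n\,\xi:q-\tr\xi\tr q=n\,\xi^D:q$. Therefore
\[
D^2G(\xi)\big([W,\xi],[W,\xi]\big)\leq n\,(\xi^D:q)\,|W|^2\,.
\]
Given $\zeta\in\sz$ we choose $W=-[q,\zeta]$. Then $[W,q]:\zeta=\tr([q,\zeta]W)=|W|^2$. By \eqref{rot} and the Cauchy--Schwarz inequality for the form
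$D^2G(\xi)$ we arrive at
\begin{equation}\label{comm 1}
\big|[q,\zeta]\big|^2\leq n\,(\xi^D:q)\,D^2G(\xi)(\zeta,\zeta)\,.
\end{equation}

Now let $G_l$ be mollifications of $g$ with radial kernels on $\sz$. They are smooth and convex. They are also invariant, since
$\xi\mapsto O\xi O^T$ is a linear isometry of $\sz$ preserving $K$. The maps $DG_l$ are uniformly Lipschitz and converge uniformly to $Dg$. Thus
$p_l:=DG_l(\sigma)\to p$ uniformly and weakly in $W^1_2(B)$. By \eqref{comm 1} with $\zeta=\partial_k\sigma$ and Young's inequality,
\[
2\sum_{k=1}^n\big|[p_l,\partial_k\sigma]\big|\leq\lambda\,\partial_k\sigma:\partial_kp_l+\frac{n^2}{\lambda}\,\sigma^D:p_l\,.
\]
Both sides converge weakly in $L^1(B)$. This proves \eqref{comm} almost everywhere for rational $\lambda$, and then for all $\lambda$. \qed

\begin{remark}
If the $\xi_i$ are distinct and $\zeta'$ is the diagonal part of $\zeta$ in the eigenbasis, then \eqref{rot} amounts to the well-known formula
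(see, e.g., \cite{LS})
\[
D^2G(\xi)(\zeta,\zeta)=D^2G(\xi)(\zeta',\zeta')+\sum_{i\neq j}\frac{q_i-q_j}{\xi_i-\xi_j}\,\zeta_{ij}^2\,.
\]
This is the splitting mentioned in the introduction. The flat faces of Tresca's hexagon make the first block degenerate. The commutator
$[q,\zeta]$ does not depend on $\zeta'$, so that only the sign of this block is used.
\end{remark}

\emph{Step 2. Caccioppoli-type inequality.}

\begin{proposition}\label{prop cacc}
If $K$ is isotropic, then $S\leq c\,\Theta(\Theta+X)+T_1+T_2$, where
\[
T_1:=\iom\eta^{14}\,(\Psi:\sigma)\tr p\dx\,,\qquad T_2:=\iom\sigma_{ij}\,v_k\,\partial_i\partial_j\partial_k\varphi\dx\,,
\]
and where $\Psi\in C^\infty_0(B;\sz)$ depends only on $\eta$ and $n$.
\end{proposition}

\emph{Proof of Proposition \ref{prop cacc}.} As in the von Mises case (\cite{Se1}, \cite{BeF1}) we insert
\[
\partial_kv_i=2e_{ik}+2p_{ik}-\partial_iv_k
\]
into the second term of $S$. Testing $\partial_i\partial_k\sigma_{ij}=-\partial_kf_j$ with $v_k\partial_j\varphi$ and integrating by parts once more we find
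\begin{align*}
\iom\partial_k\sigma_{ij}\,\partial_iv_k\,\partial_j\varphi\dx&=\iom\partial_kf_j\,v_k\,\partial_j\varphi\dx-\iom\partial_k\sigma_{ij}\,v_k\,\partial_i\partial_j\varphi\dx\\
&=\iom\partial_kf_j\,v_k\,\partial_j\varphi\dx+\iom(\sigma:\nabla^2\varphi)(\tr e+\tr p)\dx+T_2\,.
\end{align*}
The critical term is the one containing $p_{ik}\partial_k\sigma_{ij}$. By the equilibrium equation it is a commutator up to a term of lower order:
\begin{equation}\label{key}
p_{ik}\,\partial_k\sigma_{ij}=[p,\partial_k\sigma]_{kj}+\partial_k\sigma_{ki}\,p_{ij}=[p,\partial_k\sigma]_{kj}-f_i\,p_{ij}\,.
\end{equation}
Altogether
\[
S=S_0+S_1-\iom\varphi\,Q\dx+\iom(\sigma:\nabla^2\varphi)\tr p\dx+T_2
\]
with
\begin{align*}
S_0&:=\iom\Big[-v_i\dv(\varphi\nabla f_i)+\partial_kf_j\,v_k\,\partial_j\varphi+2f_i\,p_{ij}\,\partial_j\varphi\Big]\dx\\
&\qquad+\iom\Big[(\sigma:\nabla^2\varphi)\tr e-2e_{ik}\,\partial_k\sigma_{ij}\,\partial_j\varphi\Big]\dx\,,\\
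S_1&:=-2\iom[p,\partial_k\sigma]_{kj}\,\partial_j\varphi\dx\,.
\end{align*}
H\"older's inequality, \eqref{bound 1}, \eqref{bound 2} and $|\nabla\varphi|\leq c\eta^8$ give $|S_0|\leq c\Theta(\Theta+X)$. Where $\nabla\varphi\neq0$ we apply \eqref{comm} with
$\lambda=\varphi/|\nabla\varphi|$ and obtain
\[
S_1\leq\iom\varphi\,Q\dx+256\,n^2\iom\eta^{14}|\nabla\eta|^2\Big(\sigma:p-\frac1n\tr\sigma\tr p\Big)\dx\,.
\]
Since $\|\sigma:p\|_1\leq c\Theta$, the claim follows with
\[
\Psi:=16\,\eta\,\nabla^2\eta+240\,\nabla\eta\otimes\nabla\eta-256\,n\,|\nabla\eta|^2\,\id\,.
\]
\qed

\emph{Step 3. Control of the pressure.} By \eqref{bdd} we have $|\sigma^D|\leq c+\delta|p|$, so \eqref{diss} gives $|\sigma^D||p|\leq c\,d$. Moreover
$\tr\sigma\tr p=n(\sigma:p-\sigma^D:p)$. Hence
\[
|T_1|\leq c\iom\Big[|\sigma^D||p|+|\tr\sigma\tr p|\Big]\dx\leq c\,\Theta\,.
\]
For $T_2$ we use the following estimate, which does not need isotropy.

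\begin{proposition}\label{prop press}
Suppose \eqref{bdd} and let $1<s\leq2$. Then for all $\Xi\in L^2(B;\rz^{n\times n})$
\[
\Big|\int_B\sigma:\Xi\dx\Big|\leq c\,\Theta\,\|\Xi\|_{L^s(B)}+c\sqrt\delta\,\|\Xi\|_{L^2(B)}\,.
\]
\end{proposition}

\emph{Proof of Proposition \ref{prop press}.} Let $\mu$ be the mean value of $\tr\Xi$ on $B$. Bogovskii's operator (see \cite{Ga}, Section III.3) provides a field
$w\in W^1_2(B;\rz^n)$ with zero trace such that $\dv w=\tr\Xi-\mu$ and $\|w\|_{W^1_r(B)}\leq c\|\Xi\|_{L^r(B)}$ for both $r=s$ and $r=2$. From $\dv\sigma=-f$ we get
\[
\int_B\sigma:\Xi\dx=\int_B\sigma^D:(\Xi-\nabla w)\dx+\frac{\mu}{n}\int_B\tr\sigma\dx+\int_Bf\cdot w\dx\,.
\]
It remains to use $|\sigma^D|\leq c+\delta|p|$, $\|\delta p\|_2\leq c\sqrt\delta$, \eqref{bound 1} and \eqref{bound 2}. \qed

The choice $\Xi=v_k\partial_k\nabla^2\varphi$, $s=n/(n-1)$ and \eqref{bound 2} give $|T_2|\leq c\Theta^2$. In particular
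\begin{equation}\label{main}
|T_1|+|T_2|\leq c\,\Theta\,(\Theta+X)\,.
\end{equation}

\emph{Step 4. Conclusion.} Proposition \ref{prop cacc} and \eqref{main} show $S\leq c\Theta(\Theta+X)$. The quantity $Y$ of Lemma \ref{lemma diff} is comparable to $X^2$.
In case \eqref{H} we therefore have $X^2\leq c(1+X)$. In case \eqref{PR} we have
\[
X(t)^2\leq c\,\|\eta^8\nabla\sigma_0\|_2^2+c\int_0^T\Theta^2\,\D t'+c\int_0^tX^2\,\D t'\,.
\]
Since $X$ is bounded for fixed $\delta$, Gronwall's lemma applies. In both cases Lemma \ref{lemma approx} gives $X\leq c$ uniformly in $\delta$ and $t$.
This bound passes to the weak limit $\osig$, and \eqref{reg} follows by covering $\overline{\Omega'}$ with finitely many balls. \qed

\subsection{Yield conditions with unbounded deviatoric stress}

In soils, rock and masonry the admissible shear stress grows with the pressure, and \eqref{bdd} fails. For $n=3$ and $0\leq\theta<1$ we
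consider the condition
\begin{equation}\label{ray}
-r\operatorname{diag}(1,\theta,\theta)\in K\qquad\mbox{for all }r\geq0\,.
\end{equation}

\begin{theorem}\label{theo 2}
Let the general assumptions of Section \ref{intro} hold and let $K$ be isotropic. Then the solutions of \eqref{H} and \eqref{PR} have the
regularity \eqref{reg} in each of the following cases:
\begin{itemize}
\item[i)] $n=2$;
\item[ii)] $n=3$, and \eqref{ray} holds for some $\theta<1/2$;
\item[iii)] $n=3$, and $K$ is a Drucker--Prager cone \eqref{dp} with arbitrary $a>0$, $k\geq0$.
\end{itemize}
\end{theorem}

\begin{remark}
Case ii) contains Rankine's condition $\lambda_{\max}(\xi)\leq k$, $k\geq 0$, and thereby the no-tension material. The Mohr--Coulomb condition
\[
(1+\sin\vartheta)\,\lambda_{\max}(\xi)-(1-\sin\vartheta)\,\lambda_{\min}(\xi)\leq2k\cos\vartheta
\]
satisfies \eqref{ray} with $\theta=(1-\sin\vartheta)/(1+\sin\vartheta)$. It is covered if $\sin\vartheta>1/3$, that is, for friction angles above about
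$19.5^\circ$. For $n=3$ and $0<\sin\vartheta\leq1/3$ we do not know whether \eqref{reg} holds, unless the cone is capped so that Theorem \ref{theo 1} applies.
\end{remark}

\emph{Proof of Theorem \ref{theo 2}.} We only have to verify \eqref{main}. By \eqref{bound 1} and Sobolev's inequality for $n\leq3$,
\begin{equation}\label{sob}
\|\eta^8\sigma\|_6\leq c\,\|\eta^8\sigma\|_{W^1_2(B)}\leq c\,(1+X)\,.
\end{equation}
Hence $|T_2|\leq c\|\eta^8\sigma\|_n\|v\|_{L^{n/(n-1)}(B)}\leq c\Theta(1+X)$ in all three cases. We write
\[
T_1=\iom\zeta\,m\dx\,,\qquad m:=\eta\tr p\,,\quad\zeta:=\eta^{13}\,\Psi:\sigma\,,\quad\|\zeta\|_{W^1_2(B)}\leq c\,(1+X)\,.
\]

\emph{Step 1. The planar case.} As in \cite{BM} we use that \eqref{bound 2} controls $v$ in $L^2(B)$ if $n=2$. Since $\tr p=\dv v-\tr e$, we get
\[
|T_1|=\Big|\iom\big[v\cdot\nabla(\eta\zeta)+\eta\zeta\tr e\big]\dx\Big|\leq c\,\Theta\,(1+X)\,.
\]
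This proves i). From now on $n=3$.

\emph{Step 2. A potential estimate for the plastic dilatation.}

\begin{proposition}\label{prop pot}
Suppose \eqref{iso} and \eqref{ray}, and let $0<\gamma\leq1$, $\gamma<2(1-\theta)$. Then $\tr p\geq0$ and
\[
\iom\frac{m(x)}{|x-y|^{\gamma}}\dx\leq c\,\Theta\qquad\mbox{for all }y\in\spt\eta\,.
\]
\end{proposition}

\emph{Proof of Proposition \ref{prop pot}.} For each unit vector $\nu$ the set $K$ contains the matrices $-r(\theta\id+(1-\theta)\nu\otimes\nu)$. Inserting them
into \eqref{normal} and letting $r\to\infty$ we find
\begin{equation}\label{polar}
\theta\tr p+(1-\theta)\,p\nu\cdot\nu\geq0\,.
\end{equation}
Summation over an orthonormal basis gives $\tr p\geq0$. Now let $\nu=(x-y)/|x-y|$ and
\[
\tau(x):=|x-y|^{-\gamma}\big[(2-\gamma)\,\id+\gamma\,\nu\otimes\nu\big]\,.
\]
This field belongs to $L^2(B)\cap W^1_1(B)$, uniformly in $y$. It is divergence free, because
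\[
\dv\big(|x-y|^{-\gamma}\id\big)=-\gamma|x-y|^{-\gamma-1}\nu\,,\qquad
\dv\big(|x-y|^{-\gamma}\nu\otimes\nu\big)=(2-\gamma)|x-y|^{-\gamma-1}\nu\,.
\]
Thus $(\tau,\eps(\chi v))=0$, and \eqref{polar} shows
\[
\Big(2-\frac{\gamma}{1-\theta}\Big)\iom\frac{\chi\tr p}{|x-y|^\gamma}\dx\leq\iom\chi\,\tau:p\dx
=-\iom\tau:\big(\chi e+v\otimes\nabla\chi\big)\dx\,.
\]
The right-hand side is at most $c\Theta$, since $\spt\nabla\chi$ has positive distance from $\spt\eta$. As $\eta\leq\chi$, the claim follows. \qed

In case ii) we may take $\gamma=1$. Let $\Phi(z):=1/(4\pi|z|)$ and $U:=\Phi*m$. Then
\[
\int_{\rz^3}|\nabla U|^2\dx=\iom U\,m\dx\leq c\,\Theta^2\,,\qquad|T_1|=\Big|\iom\nabla\zeta\cdot\nabla U\dx\Big|\leq c\,\Theta\,(1+X)\,.
\]
This proves ii).

For the set \eqref{dp}, condition \eqref{ray} means $\sqrt{2/3}\,(1-\theta)\leq a(1+2\theta)$. If $a\geq1/4$, this holds for some $\theta<1/2$, and we are
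done. So let $b:=3a<3/4$. Condition \eqref{ray} still holds for $\theta$ close to $1$, and we fix $\gamma>0$ according to Proposition \ref{prop pot}.

\emph{Step 3. A pointwise bound for the pressure in the plastic zone.} Subtracting the apex $\frac{k}{3a}\id$ from $\sigma$ and from $K$ changes $T_1$
by at most $c\|p\|_1\leq c\Theta$. It does not affect $p$, $X$, \eqref{diffeq} or the validity of the preceding bounds. We may therefore suppose
that $k=0$, so that $K$ is a cone with apex $0$. Then
\[
\hsig=P\,(-\id+bM)\qquad\mbox{with}\quad0\leq P\leq|\sigma|\,,\quad\tr M=0\,,\quad|M|\leq1\,.
\]
By \eqref{normal} we have $\hsig:p=0$ and $\xi:p\leq0$ for all $\xi\in K$. The latter means $b|p^D|\leq\tr p$. Consequently
\begin{align*}
Z(x,y)&:=\big(\sigma(y)-\sigma(x)\big):\big(p(y)-p(x)\big)\\
&\phantom{:}=\delta|p(y)-p(x)|^2-\hsig(x):p(y)-\hsig(y):p(x)\ \geq\ -\hsig(y):p(x)\,.
\end{align*}
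If $p(x)\neq0$, we let $L(x):=b\,p^D(x)/\tr p(x)$ and $N(x):=-\id+bL(x)$. Then $|L(x)|\leq1$, so $N(x)$ is invertible with $|N(x)^{-1}|\leq c$. Moreover
\[
-\hsig(y):p(x)=P(y)\tr p(x)\big(1-M(y):L(x)\big)\geq\frac12P(y)\tr p(x)\,|M(y)-L(x)|^2\,.
\]
It follows that
\begin{equation}\label{round}
\tr p(x)\,\big|\hsig(y)-P(y)N(x)\big|^2\leq2\,P(y)\,Z(x,y)\,.
\end{equation}
For $y=x$ this gives $\hsig(x)=P(x)N(x)$.

The operators $\mathcal{R}_{ik}w:=\partial_i\partial_k(\Phi*w)$ are bounded in $L^2(\rz^3)$. They satisfy $\mathcal{R}_{kk}w=-w$ and, almost everywhere,
\[
\mathcal{R}_{ik}w(x)=-\frac13\,\id_{ik}\,w(x)+{\rm p.v.}\!\int\partial_i\partial_k\Phi(x-y)\,w(y)\dy
\]
(see \cite{St}, Chapters II and III). Let $J:=\dv(\eta^9\sigma)=9\eta^8\sigma\nabla\eta-\eta^9f$. For any constant invertible $N\in\sz$ we decompose
$\eta^9\sigma=\eta^9PN+E+\delta\eta^9p$ with $E:=\eta^9(\hsig-PN)$. From $\mathcal{R}_{ik}(\eta^9\sigma_{jk})=\partial_i\Phi*J_j$ we obtain
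\[
\eta^9P=(N^{-1})_{ij}\Big[\mathcal{R}_{ik}E_{jk}+\delta\,\mathcal{R}_{ik}(\eta^9p_{jk})-\partial_i\Phi*J_j\Big]\,.
\]
By linearity, this identity and the integral formula for $\mathcal{R}_{ik}E_{jk}$ hold outside a null set which is independent of $N$. At almost every $x$ with
$p(x)\neq0$ we may thus choose $N=N(x)$, and then $E(x)=0$. By \eqref{sob} we have $|\partial_i\Phi*J_j|\leq c\|J\|_6\leq c(\Theta+X)$. Hence
\begin{equation}\label{point}
(\eta^9P)(x)\leq c\int_B\frac{\eta^9(y)\,|\hsig(y)-P(y)N(x)|}{|x-y|^3}\dy+c\,\delta\,\big|\mathcal{R}(\eta^9p)\big|(x)+c\,(\Theta+X)\,,
\end{equation}
where $\mathcal{R}(\eta^9p)$ stands for all $\mathcal{R}_{ik}$ applied to all entries.

\emph{Step 4. Conclusion.} We have $|\sigma|\leq cP+\delta|p|$, and $\delta\|p\|_2^2\leq c$. We multiply \eqref{point} by $\eta^5\tr p$ and integrate. By \eqref{round},
\begin{multline*}
\eta^5(x)\,\eta^9(y)\tr p(x)\,\big|\hsig(y)-P(y)N(x)\big|\\
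\leq\Big[2\,m(x)\,(\eta^9P)(y)\Big]^{\frac12}\Big[\eta^9(x)\,\eta^9(y)\,Z(x,y)\Big]^{\frac12}\,.
\end{multline*}
With $\beta:=\frac12-\frac{\gamma}{12}$, Young's inequality therefore gives
\[
|T_1|\leq c\,\Theta\,(\Theta+X)+c\,I_1+c\,I_2\,,
\]
\[
I_1:=\int_B\int_B\frac{m(x)\,(\eta^9P)(y)}{|x-y|^{3-\beta}}\dx\dy\,,\qquad
I_2:=\int_B\int_B\frac{\eta^9(x)\,\eta^9(y)\,Z(x,y)}{|x-y|^{3+\beta}}\dx\dy\,.
\]
Note that $3-\beta=\frac16\gamma+\frac56(3-\frac{\gamma}{10})$. For $y\in\spt\eta$, H\"older's inequality and Proposition \ref{prop pot} show
\[
\Bigg(\int_B\frac{m(x)}{|x-y|^{3-\beta}}\dx\Bigg)^{\frac65}\leq c\,\Theta^{\frac15}\int_B\frac{m(x)}{|x-y|^{3-\gamma/10}}\dx\,.
\]
The integral of the right-hand side over $y\in B$ is at most $c\Theta^{6/5}$. Thus $I_1\leq c\Theta\|\eta^9P\|_6\leq c\Theta(1+X)$.

For $I_2$ we let $\psi_h:=\eta^9\,\eta^9(\cdot+h)$, so that
\[
I_2=\int_{|h|\leq\operatorname{diam}B}|h|^{-3-\beta}\iom\psi_h\,\Delta_h\sigma:\Delta_hp\dx\,\D h\,.
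\]
The function $\psi_h$ is admissible in \eqref{diffeq} for every $h$, and $\Delta_hv=\Delta_h(\chi v)$ on its support. We have
\[
\psi_h\Delta_h\sigma=\eta^9\Delta_h(\eta^9\sigma)-\Delta_h(\eta^9)\,\eta^9\sigma\,,\qquad|\nabla\psi_h|\leq c\,\eta^8\,\eta^8(\cdot+h)\,.
\]
By \eqref{sob} this implies $\|\psi_h\Delta_h\sigma\|_2\leq c|h|(1+X)$ and $\big\||\nabla\psi_h||\Delta_h\sigma|\big\|_6\leq c(1+X)$. Now \eqref{diffeq} and \eqref{shift} with $s=6/5$ yield
\begin{align*}
\iom\psi_h\,\Delta_h\sigma:\Delta_hp\dx&\leq c\,|h|\,(1+X)\,\|e\|_2+c\,(\Theta+X)\,\|\Delta_h(\chi v)\|_{6/5}\\
&\leq c\,|h|^{\frac12}\,\Theta\,(\Theta+X)\,.
\end{align*}
Since $\beta<1/2$, we conclude $I_2\leq c\Theta(\Theta+X)$. This gives \eqref{main} in case iii) and completes the proof of Theorem \ref{theo 2}. \qed

\section{Anisotropic yield conditions}\label{aniso}

By Theorem \ref{theo 1} and \cite{BGM}, either isotropy or positive curvature of the deviatoric section leads to \eqref{reg}. We finally show
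what remains if both are missing.

\begin{theorem}\label{theo 3}
Let $n\geq2$.
\begin{itemize}
\item[i)] Under the general assumptions of Section \ref{intro} and \eqref{bdd}, the solutions of \eqref{H} and \eqref{PR} belong to the fractional space
$W^\beta_{2,\loc}(\Omega;\sz)$ for every $\beta<1/2$, in case \eqref{PR} uniformly in $t$.
\item[ii)] Let $A$ be the identity, $\rho=0$ and
\[
K=\big\{\xi\in\sz:\ |\xi_{ij}|\leq1,\ |\xi_{ii}-\xi_{jj}|\leq1\mbox{ for all }i\neq j\big\}\quad\mbox{(no summation)}\,.
\]
For both problems there are $\Omega$, $\Gamma$, a smooth datum $u_0$ and, in case \eqref{PR}, a constant $\sigma_0$ such that $\osig$ jumps across a
hyperplane inside $\Omega$ (for all $t>0$). In particular $\osig$ is not of class $W^{1/2}_{2,\loc}(\Omega;\sz)$.
\end{itemize}
\end{theorem}

Part i) is a routine difference quotient estimate, included to identify the threshold. The mechanism in ii), a stress discontinuity along a
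slip plane, is familiar from crack tip fields in ideally plastic crystals (see \cite{RN}).

\emph{Proof of Theorem \ref{theo 3}.} i) Take $\psi=\varphi$ and $|h|$ small in \eqref{diffeq}. The right-hand side equals
\[
\iom\varphi\,\Delta_hf\cdot\Delta_hv\dx-\int_B\sigma:\Delta_{-h}\big(\Delta_hv\otimes\nabla\varphi\big)\dx\,.
\]
Let $1<s<n/(n-1)$. By Proposition \ref{prop press}, \eqref{bound 2} and \eqref{shift} this is at most
\[
c\,\Theta\,\|\Delta_h(\chi v)\|_s+c\sqrt\delta\,|h|\,\|\nabla v\|_2\leq c\,\Theta^2\,|h|^{1-n+n/s}\,.
\]
After an integration in time in case \eqref{PR} we obtain $\|\eta^8\Delta_h\sigma\|_2^2\leq c|h|^{1-n+n/s}$. The same bound holds for $\osig$, and the exponent
tends to $1$ as $s\downarrow1$.

ii) We consider the polygon
\[
\omega:=\big((-1,0]\times(-1,1)\big)\cup\big((0,1)\times(-2,2)\big)
\]
and let $\Omega:=\omega\times(0,1)^{n-2}$, $\Gamma:=\partial\omega\times(0,1)^{n-2}$. With the standard basis $\ee_i$ and the Heaviside function $H$ we put
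\[
\sigma_0:=\ee_1\otimes\ee_2+\ee_2\otimes\ee_1\,,\qquad\sigma_1:=H(x_1)\,\ee_2\otimes\ee_2\,,\qquad\osig(t):=\sigma_0+t\sigma_1\,.
\]
Extending the elements of $V$ by zero to $\rz^2\times(0,1)^{n-2}$ we see that $\sigma_0$, $\sigma_1\in\Sigma$. Hence $\osig(t)\in\mathcal{K}$ for $0\leq t\leq1$.

The corresponding velocity is $(x_2+3)H(x_1)\ee_2$. As in \cite{BF}, Section 2, we approximate it with fixed boundary values in such a way that
the derivative in the elastic direction $x_2$ converges strongly. Let $\Lambda$ be smooth and nondecreasing with $\Lambda=0$ on $(-\infty,1]$ and
$\Lambda=1$ on $[4,\infty)$, and let
\[
w_\lambda(x):=(x_2+3)\,\Lambda\big(\lambda x_1+x_2^2\big)\,,\qquad\lambda\geq4\,.
\]
On $\Gamma$ the second factor equals $0$ where $x_1<0$, $\Lambda(x_2^2)$ where $x_1=0$, and $1$ where $x_1>0$. Thus $(w_\lambda-w_4)\ee_2\in V$. Moreover
$\partial_1w_\lambda\geq0$ in $\Omega$, and $\partial_2w_\lambda\to H(x_1)$ boundedly and almost everywhere as $\lambda\to\infty$.

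For $\tau\in\mathcal{K}$ the field $\varkappa:=\tau-\osig(t)$ belongs to $\Sigma$ and satisfies $\varkappa_{12}\leq0$. Therefore
\[
\big(\eps(w_4\ee_2),\varkappa\big)=\iom\big[\varkappa_{12}\,\partial_1w_\lambda+\varkappa_{22}\,\partial_2w_\lambda\big]\dx
\leq\iom\varkappa_{22}\,\partial_2w_\lambda\dx\to(\sigma_1,\varkappa)\,,
\]
that is,
\[
\big(\sigma_1-\eps(w_4\ee_2),\,\tau-\osig(t)\big)\geq0\qquad\mbox{for all }\tau\in\mathcal{K},\ 0\leq t\leq1\,.
\]
So $\osig$ solves \eqref{PR} with $T=1$ and $u_0=t\,w_4\ee_2$. For $u_0=(2x_1+w_4)\ee_2$ we have $\osig(1)-\eps(u_0)=\sigma_1-\eps(w_4\ee_2)$, and the same
inequality shows that $\osig(1)$ solves \eqref{H}. \qed

\begin{thebibliography}{99}

\bibitem{BGM} Babadjian, J.-F., Giacomini, A., Mora, M.G., Spatial regularity for general yield criteria in dynamic and quasi-static perfect
plasticity. Preprint (2025).

\bibitem{BM} Babadjian, J.-F., Mora, M.G., Stress regularity in quasi-static perfect plasticity with a pressure dependent yield criterion.
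J. Differential Equations 264 (2018), 5109--5151.

\bibitem{BeF1} Bensoussan, A., Frehse, J., Asymptotic behaviour of Norton--Hoff's law in plasticity theory and $H^1$ regularity. In: Boundary
value problems for partial differential equations and applications, Masson, Paris, 1993, 3--25.

\bibitem{BeF2} Bensoussan, A., Frehse, J., Asymptotic behaviour of the time dependent Norton--Hoff law in plasticity theory and $H^1$
regularity. Comment. Math. Univ. Carolin. 37 (1996), 285--304.

\bibitem{BF} Bildhauer, M., Fuchs, M., Variational problems of splitting-type with mixed linear-superlinear growth conditions.
arXiv:2005.00790 (2020).

\bibitem{DDM} Dal Maso, G., DeSimone, A., Mora, M.G., Quasistatic evolution problems for linearly elastic-perfectly plastic materials.
Arch. Ration. Mech. Anal. 180 (2006), 237--291.

\bibitem{De} Demyanov, A., Regularity of stresses in Prandtl--Reuss perfect plasticity. Calc. Var. Partial Differential Equations 34 (2009), 23--72.

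\bibitem{FGM} Francfort, G.A., Giacomini, A., Marigo, J.-J., The taming of plastic slips in von Mises elasto-plasticity. Interfaces Free
Bound. 17 (2015), 497--516.

\bibitem{FS} Fuchs, M., Seregin, G., Variational methods for problems from plasticity theory and for generalized Newtonian fluids. Lecture
Notes in Mathematics 1749, Springer, Berlin, 2000.

\bibitem{Ga} Galdi, G.P., An introduction to the mathematical theory of the Navier--Stokes equations. Steady-state problems. Second
edition, Springer, New York, 2011.

\bibitem{Jo} Johnson, C., Existence theorems for plasticity problems. J. Math. Pures Appl. 55 (1976), 431--444.

\bibitem{LS} Lewis, A.S., Sendov, H.S., Twice differentiable spectral functions. SIAM J. Matrix Anal. Appl. 23 (2001), 368--386.

\bibitem{RN} Rice, J.R., Nikolic, R., Anti-plane shear cracks in ideally plastic crystals. J. Mech. Phys. Solids 33 (1985), 595--622.

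\bibitem{Se1} Seregin, G.A., On the differentiability of extremals of variational problems of the mechanics of ideally elastoplastic media
(Russian). Differentsial'nye Uravneniya 23 (1987), 1981--1991.

\bibitem{Se2} Seregin, G.A., Differentiability properties of the stress tensor in the Coulomb--Mohr theory of plasticity (Russian). Algebra i
Analiz 4 (1992), no.~6.

\bibitem{St} Stein, E.M., Singular integrals and differentiability properties of functions. Princeton University Press, Princeton, 1970.

\bibitem{Su} Suquet, P.-M., Sur les \'equations de la plasticit\'e: existence et r\'egularit\'e des solutions. J. M\'ecanique 20 (1981), 3--39.

\bibitem{Te} Temam, R., Mathematical problems in plasticity. Gauthier-Villars, Paris, 1985.

\end{thebibliography}

\end{document}
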